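\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\def\phi{\varphi}
\def\eps{\varepsilon}
\def\cD{{\mathcal D}}
\def\cK{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\ee{{\mathrm e}}
\def\dd{{\mathrm d}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Generic failure of the hot spots conjecture]{On the generic failure of the hot spots conjecture in dimensions three and higher}
\author{Claude}
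\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Laplacian with Neumann or mixed Dirichlet--Neumann boundary conditions in dimension $n \geq 3$. We prove that the counterexamples to the hot spots conjecture form an open and dense set among the $C^1$-deformations of any domain with smooth Neumann boundary. In particular, there are smooth domains in $\R^3$, arbitrarily $C^1$-close to the ball, whose second Neumann eigenfunction attains both extrema in the interior only. For a generic deformation, no non-constant eigenfunction has even a local extremum on the Neumann boundary. Moreover, we find the exact regularity threshold: the ball is a $C^{1,\omega}$-limit of counterexamples if and only if the modulus $\omega$ violates the Dini condition. The proofs rest on a method for steering the Hessian of an eigenfunction at its boundary maximum.
\end{abstract}

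\maketitle

\section{Introduction}

The hot spots conjecture of Rauch predicts that the first non-constant Neumann eigenfunction of the Laplacian attains its extrema on the boundary. In the plane it fails for certain domains with holes \cite{BW99}. After many results for special classes, e.g.\ \cite{AB04,BB99,JN00,JM20}, a proof for all smooth, simply connected planar domains was given in the recent preprint \cite{O26}; see \cite{B26} for Lipschitz domains.

The present article deals with dimensions $n \geq 3$. For a bounded Lipschitz domain $\Omega \subset \R^n$ we study the problem
\begin{align}\label{eq:EV}
 \begin{cases}
 - \Delta u = \lambda u & \text{in}~\Omega, \\
 \hspace{2.2mm} \partial_\nu u = 0 & \text{on}~\Gamma, \\
 \hspace{5.8mm} u = 0 & \text{on}~\Gamma^c,
 \end{cases}
\end{align}
where $\Gamma$ is a non-empty, relatively open, smooth part of $\partial \Omega$ and $\Gamma^c = \partial \Omega \setminus \overline \Gamma$. The Neumann problem $\Gamma = \partial \Omega$ is included; otherwise the two parts are assumed to have a Lipschitz interface, see Hypothesis \ref{hyp}. The eigenvalues are denoted by $\lambda_1 < \lambda_2 \leq \dots$, and eigenfunctions are taken real. Rauch's conjecture concerns $\lambda_2$ in the Neumann case. Its counterpart for $\Gamma^c \neq \emptyset$ is the question of Ba\~nuelos, Pang and Pascu \cite{BPP04} under which geometric conditions the positive first eigenfunction has its maximum only on $\Gamma$. In the plane, Aldeghi and Rohleder \cite{AR24} found sufficient conditions in terms of the directions of the normal vectors; see also \cite{H25}.

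In higher dimensions the hot spots property is known for special classes such as balls, products, and certain generalized lip domains and symmetric domains; see \cite{KR24} and the references there. On the other hand, de Dios Pont \cite{D24} constructed convex counterexamples in all sufficiently large dimensions. De Dios Pont, Hsu and Taylor \cite{DHT25} obtained counterexamples in each dimension by inserting a Neumann sieve into a ball, and Atar and Burdzy \cite{AB26} recently found a starlike Lipschitz counterexample in $\R^3$, a ball carrying a fine system of long radial walls. In the latter two constructions a drastic change of the boundary turns an essentially radial function into the second eigenfunction. This leaves open whether in a fixed dimension, say in $\R^3$, the conjecture holds for domains with a tame boundary, or for typical ones. Our first result shows that it fails next to the ball.

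\begin{theorem}\label{thm:ball}
Let $n \geq 3$ and $\eps > 0$. There exists $f \in C^\infty (S^{n-1})$ with $\|f\|_{C^1} < \eps$ such that the second Neumann eigenvalue of
\[
 \Omega = \big\{ r \xi : \xi \in S^{n-1},\ 0 \leq r < 1 + f (\xi) \big\}
\]
is simple and its eigenfunction $u$ satisfies
\[
 \min_{\overline \Omega} u < \min_{\partial \Omega} u \quad \text{and} \quad \max_{\partial \Omega} u < \max_{\overline \Omega} u.
\]
\end{theorem}

For small $\eps$ these domains are starlike with respect to every point of a ball of radius almost one, and their normal vectors are uniformly close to those of the sphere. By \cite{O26} no such domains exist for $n = 2$.

Theorem \ref{thm:ball} is a special case of a result which holds for every domain and every eigenvalue. To state it, let $\omega : (0, \infty) \to (0, 1]$ be a {\em modulus}, by which we mean that $\omega (r)$ is non-decreasing and $\omega (r)/r$ is non-increasing. We denote by $\cD_\omega$ the Baire space of $C^{1, \omega}$-diffeomorphisms of $\R^n$ defined in Section \ref{sec:prelim}. Smooth maps are dense in it, and the choice $\omega \equiv 1$ gives the $C^1$-topology. For $\Phi \in \cD_\omega$ let $\lambda_k (\Phi)$ be the eigenvalues of \eqref{eq:EV} on $\Phi (\Omega)$ with Neumann part $\Phi (\Gamma)$. Recall the Dini condition
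\begin{align}\label{eq:Dini}
 \int_0^1 \frac{\omega (r)}{r} \, \dd r < \infty.
\end{align}
It holds for H\"older moduli, and it fails if $\omega \equiv 1$ or if $\omega (r) = 1/|\log r|$ near zero. The following is the main result of this article.

\begin{theorem}\label{thm:main}
Let $n \geq 3$, let $\Omega$ and $\Gamma$ satisfy Hypothesis \ref{hyp}, and assume that $\omega$ violates \eqref{eq:Dini}. Then the following hold.
\begin{enumerate}
 \item[(i)] For each $k$ with $\lambda_k > 0$ there is an open and dense set of $\Phi \in \cD_\omega$ such that $\lambda_k (\Phi)$ is simple and each corresponding eigenfunction $u$ which takes positive values satisfies
 \[
  \max_{\Phi (\partial \Omega)} u < \max_{\Phi (\overline \Omega)} u.
 \]
 \item[(ii)] There is a dense $G_\delta$-set of $\Phi \in \cD_\omega$ such that no non-constant eigenfunction on $\Phi (\Omega)$ has a local maximum or minimum, relative to $\Phi (\overline \Omega)$, at a point of $\Phi (\Gamma)$.
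\end{enumerate}
\end{theorem}

Thus in dimension $n \geq 3$ a generic $C^1$-domain violates the hot spots conjecture, and every smooth domain is a $C^1$-limit of smooth counterexamples. For $k = 1$ the theorem bears on the question of \cite{BPP04}: in these dimensions the hot spots property does not follow from any condition which is stable under $C^1$-small deformations and is met by some domain satisfying Hypothesis \ref{hyp}. The gap in (i) is necessarily small near a domain which has the hot spots property. Our deformations do not preserve convexity, and the conjecture for convex domains in $\R^3$ is not decided here.

The second aim of this article is to show that the assumption on $\omega$ is optimal.

\begin{theorem}\label{thm:stable}
Let Hypothesis \ref{hyp} and \eqref{eq:Dini} hold, and let $\lambda_k > 0$. Assume that each eigenfunction for $\lambda_k$ which takes positive values attains its maximum only at points of $\Gamma$ at which its Hessian is negative definite. Then for all $\Phi$ near the identity in $\cD_\omega$, each eigenfunction for $\lambda_k (\Phi)$ which takes positive values attains its maximum only on $\Phi (\Gamma)$.

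In particular, for $n \geq 3$ the ball is a $C^{1, \omega}$-limit of counterexamples to the hot spots conjecture if and only if \eqref{eq:Dini} fails.
\end{theorem}

Let us describe the method. At a point where $u|_\Gamma$ is maximal, $- D^2 u$ splits into a tangential block $A$ and a normal entry $b$. If $b < 0$, then $u$ takes larger values inside the domain. A bump of slope $\eps$, placed on a small annulus around this point, changes $(A, b)$ by an amount of order $\eps$, however small the annulus is. We show that every trace-free change can be realized to first order, unless the Hessian is a multiple of the identity. For $n \geq 3$ this single obstruction can be bypassed. Bumps on nested annuli of radii $\delta_m$, with slopes proportional to $\omega (\delta_m)$, then move the Hessian into the region $b < 0$, provided that $\sum_m \omega (\delta_m)$ diverges.

The idea that non-Dini perturbations make the Taylor coefficients of a solution drift from scale to scale is known in regularity theory; see Kozlov and Maz'ya \cite{KM03} and, for the gradient in the Neumann problem, McOwen and Maz'ya \cite{MM16}. We also use transversality in the manner of Uhlenbeck \cite{U76} and Henry \cite{H05} and, for Theorem \ref{thm:stable}, the polynomial approximation scheme of Caffarelli \cite{C89}.

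The article has the following structure. Section \ref{sec:prelim} collects notation and standard facts. In Section \ref{sec:bump} we compute the effect of a single bump. Theorems \ref{thm:ball} and \ref{thm:main} are proven in Section \ref{sec:main}, and Theorem \ref{thm:stable} in Section \ref{sec:stable}. An appendix treats the generic simplicity of eigenvalues.

\section{Preliminaries}\label{sec:prelim}

Here we introduce the deformations and recall how eigenfunctions depend on them. We write $x = (x', x_n)$ for points of $\R^n$, $\HH = \{x_n > 0\}$, $B_r (p)$ for open balls, $B_r = B_r (0)$ and $B_r^+ = B_r \cap \HH$. The following is assumed throughout.

\begin{hypothesis}\label{hyp}
The set $\Omega \subset \R^n$, $n \geq 3$, is a bounded, connected Lipschitz domain, $\Gamma \subset \partial \Omega$ is non-empty, relatively open and of class $C^\infty$, and $\Gamma^c = \partial \Omega \setminus \overline \Gamma$. Each point of $\overline \Gamma \setminus \Gamma$ is the origin of a bi-Lipschitz chart in which $\Omega$ is given by $\{x_1 > 0, x_n > 0\}$ and $\Gamma$ by $\{x_1 > 0, x_n = 0\}$.
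\end{hypothesis}

The problem \eqref{eq:EV} is understood weakly in $H^1_{0, \Gamma^c} (\Omega)$, the space of $H^1$-functions whose trace vanishes on $\Gamma^c$.

\subsection{Deformations}

For a modulus $\omega$ let $X_\omega$ be the completion of $C_0^\infty (\R^n; \R^n)$ in the norm
\[
 \|\theta\|_\omega = \|\theta\|_{C^1} + \sup_{x \neq y} \frac{|D \theta (x) - D \theta (y)|}{\omega (|x - y|)},
\]
and let $\cD_\omega$ consist of all $C^1$-diffeomorphisms $\Phi$ of $\R^n$ with $\Phi - \id \in X_\omega$. This is an open subset of $\id + X_\omega$ and hence a Baire space. We call $\Phi$ {\em smooth} if $\Phi - \id \in C_0^\infty$. In this case $\Phi (\Omega)$ and $\Phi (\Gamma)$ satisfy Hypothesis \ref{hyp}, and $\Psi \mapsto \Psi \circ \Phi$ is continuous on $\cD_\omega$, since $\omega (L r) \leq L \omega (r)$ for $L \geq 1$ and $\omega (r) \geq \omega (1) \min \{1, r\}$. When looking for deformations near a smooth $\Phi$, we may therefore replace $\Omega$ by $\Phi (\Omega)$ and assume $\Phi = \id$.

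\subsection{Eigenfunctions on deformed domains}

A function $u$ is an eigenfunction on $\Phi (\Omega)$ with eigenvalue $\lambda$ if and only if $U = u \circ \Phi \in H^1_{0, \Gamma^c} (\Omega)$ is non-trivial and
\begin{align}\label{eq:pullback}
 \int_\Omega a_\Phi \nabla U \cdot \nabla \zeta = \lambda \int_\Omega \rho_\Phi U \zeta, \quad \zeta \in H^1_{0, \Gamma^c} (\Omega),
\end{align}
where $\rho_\Phi = |\det D \Phi|$ and $a_\Phi = \rho_\Phi (D \Phi)^{-1} (D \Phi)^{-\top}$. Bi-Lipschitz charts, even reflection across $\Gamma$ and odd reflection across $\Gamma^c$ reduce boundary estimates to the interior De Giorgi--Nash--Moser estimates \cite[Theorems 8.17 and 8.24]{GT}. This gives two facts, with constants locally uniform in $\Phi$ for the $C^1$-topology and in $\lambda$. First, if $u$ is $L^2$-normalized, then $U$ is bounded in $C^\alpha (\overline \Omega)$ for some $\alpha \in (0, 1)$, and it vanishes on $\partial \Omega \setminus \Gamma$. Second, let $y \in \Phi (\overline \Omega)$ and let $z \in H^1 (\Phi (\Omega))$ solve $- \Delta z = \lambda z + f$ in $\Phi (\Omega) \cap B_s (y)$ with the boundary conditions of \eqref{eq:EV}. Then, using also the embedding $H^1 \subset L^{2n/(n-2)}$,
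\begin{align}\label{eq:Moser}
 |z (y)| \leq C \big( s^{1 - n/2} \|z\|_{H^1} + s^2 \|f\|_\infty \big), \quad 0 < s \leq s_0.
\end{align}

If $\Phi_j \to \Phi$ in $C^1$, then the coefficients in \eqref{eq:pullback} converge uniformly. Hence $\lambda_k (\Phi_j) \to \lambda_k (\Phi)$ by the min-max principle, and any sequence of corresponding pulled back normalized eigenfunctions has a subsequence which converges uniformly to one for $\lambda_k (\Phi)$. In particular, near a map for which $\lambda_k$ is simple we can choose normalized eigenfunctions $u_\Phi$ such that
\begin{align}\label{eq:cont}
 \Phi \mapsto u_\Phi \circ \Phi \in C (\overline \Omega) \quad \text{is continuous for the $C^1$-topology}.
\end{align}
For families $\Phi_t = \id + \sum_i t_i \theta_i$ with finitely many $\theta_i \in C_0^\infty$, analytic perturbation theory \cite[Chapter VII]{Kato} and elliptic regularity show that $u_{\Phi_t} (\Phi_t (y))$ is then smooth in $(t, y)$ for small $t$ and $y \in \Omega \cup \Gamma$.

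The next lemma is known for the Neumann problem, see \cite[Chapter 6]{H05}. A proof for our setting is included in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:simple}
For each $k$, the set of $\Phi \in \cD_\omega$ for which $\lambda_k (\Phi)$ is simple is open and dense.
\end{lemma}

\subsection{The Hessian at a boundary maximum}

Let $\cS$ be the space of all real block matrices $Q = \diag (A, b)$ with $A$ symmetric of size $n - 1$ and $b \in \R$, and let $\cS_0$ be the subspace of trace-free ones. Note that $\dim \cS_0 = n (n - 1)/2 \geq 3$. We call $Q$ {\em scalar} if it is a multiple of the identity.

For $p \in \Gamma$ let $O (p)$ be an orthogonal matrix which maps $\ee_n$ to the interior unit normal; locally it can be chosen smooth in $p$. Let $u$ be an eigenfunction with eigenvalue $\lambda > 0$ and let $p$ be a critical point of $u|_\Gamma$. Then $\nabla u (p) = 0$, and differentiation of the Neumann condition along $\Gamma$ yields
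\[
 Q (u, p) := - O (p)^\top D^2 u (p) O (p) = \diag (A, b) \in \cS.
\]
The block $- A$ is the Hessian of $u|_\Gamma$. Moreover,
\begin{align}\label{eq:locmax}
 Q (u, p) \geq 0 \quad \text{and} \quad \tr Q (u, p) > 0 \quad \text{if $p$ is a local maximum of $u$ in $\overline \Omega$}.
\end{align}
The first inequality follows from Taylor's formula. For the second, note that the trace equals $\lambda u (p)$. If $u (p) \leq 0$, then $u$ is subharmonic near $p$. By Hopf's lemma and the Neumann condition it is constant there, hence zero, which contradicts analyticity.

\section{The effect of a small bump}\label{sec:bump}

In this section we determine how an eigenfunction reacts to a deformation on a small scale near a critical point on $\Gamma$. We first solve the limit problem and then prove convergence.

\subsection{A model problem on the half-space}

A {\em profile} is a real function $\phi \in C_0^\infty (B_2 \setminus \overline{B_1})$. Given a profile, let
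\[
 T_\eps (x) = x + \eps \phi (x) \ee_n, \quad \rho_\eps = \rho_{T_\eps} = 1 + \eps \partial_n \phi, \quad a_\eps = a_{T_\eps}
\]
for small $\eps$. The coefficients are rational in $\eps$ and thus extend to small complex $\eps$; dot products are always bilinear. Let $Q = \diag (A, b) \in \cS$ and $q (x) = \frac{1}{2} x \cdot Q x$. By the Lax--Milgram lemma there is a unique $w_\eps$ in $\dot H^1 = \{w \in L^{2n/(n-2)} (\HH) : \nabla w \in L^2\}$ with
\begin{align}\label{eq:model}
 \int_\HH a_\eps \nabla w_\eps \cdot \nabla \zeta = - \int_\HH \Big( \frac{a_\eps - I}{\eps} \nabla q \cdot \nabla \zeta + \frac{\rho_\eps - 1}{\eps} (\Delta q) \zeta \Big), \quad \zeta \in C_0^\infty (\R^n).
\end{align}
It is holomorphic in $\eps$, also at $\eps = 0$, and smooth in $(\eps, x)$ up to $\partial \HH$.

We identify $\partial \HH$ with $\R^{n-1}$, write $\phi$ also for its restriction to $\partial \HH$, and mark operators in $x'$ by a prime. For real $\eps$, \eqref{eq:model} says that $V_\eps = (q + \eps w_\eps) \circ T_\eps^{-1}$ satisfies $\Delta V_\eps = \tr Q$ in $\{x_n > \eps \phi (x')\}$ and
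\begin{align}\label{eq:modelBC}
 \partial_n V_\eps = \eps \nabla' \phi \cdot \nabla' V_\eps \quad \text{at}~(x', \eps \phi (x')).
\end{align}
The functions $h = \partial_\eps V_\eps |_{\eps = 0}$ and $\widetilde h = \frac{1}{2} \partial_\eps^2 V_\eps |_{\eps = 0}$ are harmonic in $\HH$, smooth on $\overline \HH$, and belong to $\dot H^1$. They depend linearly on $Q$. As $h = w_0 - \phi \partial_n q$, we have $h = w_0$ in $\overline{B_1^+}$. Expanding \eqref{eq:modelBC} in $\eps$ gives, on $\partial \HH$,
\begin{align*}
 \partial_n h & = \nabla' \phi \cdot A x' - b \phi = \diver' (\phi A x') - (\tr Q) \phi =: g, \\
 \partial_n \widetilde h & = \nabla' \phi \cdot \nabla' h - \phi \partial_n^2 h = \diver' (\phi \nabla' h).
\end{align*}
Hence
\begin{align}\label{eq:h}
 h = - N * g \quad \text{and} \quad \widetilde h = - N * \diver' (\phi \nabla' h),
\end{align}
where $N (x) = c_n |x|^{2 - n}$, $c_n > 0$, is the Neumann kernel of $\HH$ and the convolution is taken over $\partial \HH$. In particular, $h$ is linear in $\phi$. Since $g$ vanishes near the origin, $D^2 h (0) \in \cS_0$.

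The following lemma lists what can be achieved by the choice of the profile. Item (iii) is the key to Theorem \ref{thm:main}; the others serve to reach a good starting position.

\begin{lemma}\label{lem:control}
Let $Q = \diag (A, b) \in \cS$.
\begin{enumerate}
 \item[(i)] If $Q \geq 0$ and $Q \neq 0$, then $h (0) < 0$ for some profile.
 \item[(ii)] If, in addition, $A$ is singular, then $\phi \mapsto \nabla' h (0)$ maps onto $\R^{n-1}$.
 \item[(iii)] If $Q$ is not scalar, then $\phi \mapsto D^2 h (0)$ maps onto $\cS_0$.
 \item[(iv)] If $Q \neq 0$ is scalar, then $(\Delta - n \partial_n^2) \widetilde h (0) \neq 0$ for some profile which is even in $x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $x$ ranges over $\R^{n-1}$ and we drop the primes. Let $L$ be a homogeneous differential operator on $\R^n$ with constant coefficients and put $\psi (x) = (L N) (- x, 0)$. By \eqref{eq:h} and integration by parts,
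\[
 (L h) (0) = \int_{\R^{n-1}} \phi \, \big( A x \cdot \nabla \psi + (\tr Q) \psi \big).
\]
As $\psi$ is homogeneous, $(L h) (0)$ vanishes for all profiles only if
\begin{align}\label{eq:transport}
 A x \cdot \nabla \psi + (\tr Q) \psi = 0 \quad \text{in}~\R^{n-1} \setminus \{0\}.
\end{align}

(i) For $L = 1$, \eqref{eq:transport} means $(n - 2) A = (\tr Q) I$. This gives $(n - 1) \tr Q = (n - 2) \tr A \leq (n - 2) \tr Q$, which is impossible. Thus $h (0) \neq 0$ for some $\phi$, and we may change the sign of $\phi$.

(ii) Let $\xi \in \R^{n-1}$ be orthogonal to the range and take $L = \xi \cdot \nabla$. Then $\psi (x) = c \, \xi \cdot x / |x|^n$ with $c \neq 0$, and \eqref{eq:transport} yields $\psi (x) = e^{t \tr Q} \psi (e^{t A} x)$ for $t \in \R$. As $t \to - \infty$, $e^{t A} x$ tends to the orthogonal projection of $x$ onto $\ker A$, which is non-zero for almost all $x$. Since $\tr Q > 0$, it follows that $\psi = 0$, that is, $\xi = 0$.

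(iii) Let $E = \diag (B, - \tr B) \in \cS_0$ be orthogonal to the range and take $L = \tr (E D^2)$. Then
\begin{align}\label{eq:psi}
 \psi (x) = c \, \frac{x \cdot B x}{|x|^{n + 2}}, \quad c = n (n - 2) c_n.
\end{align}
We have $x \cdot \nabla \psi = - n \psi$, so \eqref{eq:transport} becomes $\mathring A x \cdot \nabla \psi = 0$ with $\mathring A = A - \frac{\tr Q}{n} I$. Hence $\psi (x) = \psi (e^{t \mathring A} x)$. The symmetric matrix $\mathring A$ is non-zero because $Q$ is not scalar. For $x \notin \ker \mathring A$ the orbit $e^{t \mathring A} x$, $t \in \R$, is unbounded, and $\psi$ decays at infinity. Therefore $\psi = 0$ and $E = 0$.

(iv) We may assume $Q = I$. The operator in the assertion is $L = \tr (E D^2)$ with $B = I$, so that $\psi = c |x|^{-n}$ by \eqref{eq:psi}. From \eqref{eq:h} and two integrations by parts we get
\[
 (L \widetilde h) (0) = \int_{\R^{n-1}} \diver (\phi \nabla \psi) \, (N * g), \quad g = x \cdot \nabla \phi - \phi.
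\]
Take $\phi = \chi \cos (m x_1)$ with a radial profile $\chi \neq 0$, and let $m \to \infty$. On $\partial \HH$, convolution with $N$ is the Fourier multiplier $|\xi|^{-1}$, which is locally integrable as $n - 1 \geq 2$. For $f \in C_0^\infty (\R^{n-1})$ we have $m |\xi \pm m \ee_1|^{-1} \widehat f (\xi) \to \widehat f (\xi)$ in $L^1$, by dominated convergence on $|\xi| < m/2$ and by the rapid decay of $\widehat f$ elsewhere. Hence $m N * (f e^{\pm i m x_1}) = f e^{\pm i m x_1} + o (1)$ uniformly. Consequently,
\begin{align*}
 N * g & = - x_1 \chi \sin (m x_1) + o (1), \\
 \diver (\phi \nabla \psi) & = c n m \, x_1 |x|^{- n - 2} \chi \sin (m x_1) + O (1),
\end{align*}
and $m^{-1} (L \widetilde h) (0) \to - \frac{c n}{2} \int x_1^2 |x|^{- n - 2} \chi^2 < 0$.
\end{proof}

\subsection{Convergence to the model problem}\label{sec:conv}

Assume that $\lambda_k = \lambda_k (\id)$ is positive and simple. Fix $c_0 \in (0, 1/2)$ such that for $\|\Phi - \id\|_{C^1} \leq 2 c_0$ the eigenvalue $\lambda_k (\Phi)$ keeps a fixed distance from the rest of the spectrum, the constants in Section \ref{sec:prelim} are uniform, and $u_\Phi$ is defined as in \eqref{eq:cont}.

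For a profile $\phi$, $p \in \Gamma$, $0 < \delta \leq 1$ and small real $\eps$ we define the {\em bump}
\[
 \Psi = S \circ T_\eps \circ S^{-1}, \quad \text{where} \quad S (x) = p + \delta O (p) x.
\]
It equals the identity outside $B_{2 \delta} (p) \setminus \overline{B_\delta (p)}$. Since $\min \{1, r/\delta\} \leq \omega (r)/\omega (\delta)$,
\begin{align}\label{eq:cost}
 \|\Psi - \id\|_{C^1} \leq C_\phi |\eps| \quad \text{and} \quad \|\Psi - \id\|_\omega \leq C_\phi \frac{|\eps|}{\omega (\delta)}.
\end{align}
Let $\Phi$ be smooth, equal to the identity near $p$, and such that $\|\Phi - \id\|_{C^1} \leq c_0$. We define functions $v$ and $w (\eps, \cdot)$ on $S^{-1} (\Phi (\overline \Omega))$ by
\begin{align}\label{eq:vw}
 u_\Phi \circ S = u_\Phi (p) - \delta^2 v, \qquad u_{\Psi \circ \Phi} \circ \Psi \circ S = u_\Phi (p) - \delta^2 \big( v + \eps w (\eps, \cdot) \big),
\end{align}
where $w (0, \cdot)$ is understood as the limit for $\eps \to 0$.

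In the next proposition the rescaled domains are, in each bounded set, eventually of the form $\{x_n > \beta_j (x')\}$, where $\beta_j \to 0$ in $C^\infty_{\rm loc}$. Local convergence of functions refers to the identification $x \mapsto x - \beta_j (x') \ee_n$ with $\overline \HH$.

\begin{proposition}\label{prop:blowup}
Fix a profile $\phi$. Let $(\Phi_j, p_j, \delta_j)$ be data as above, with associated functions $v_j$ and $w_j$. Assume that the $p_j$ lie in a compact subset of $\Gamma$, that $\delta_j \to 0$, that $\Phi_j = \id$ on $B_{R_j \delta_j} (p_j)$ with $R_j \to \infty$, and that $v_j \to q = \frac{1}{2} x \cdot Q x$ in $C^2_{\rm loc}$, where $Q \in \cS$. Then there are $\eps_1, C > 0$ such that the following hold.
\begin{enumerate}
 \item[(i)] $v_j (x) \to q (x)$ and $w_j (\eps, x) \to w_\eps (x)$, with all derivatives in $\eps$ and $x$, uniformly for $|\eps| \leq \eps_1$ and bounded $x$.
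 \item[(ii)] For each $R \geq 4$,
 \[
  \limsup_{j \to \infty} \ \sup \big\{ |w_j (\eps, x)| : |\eps| \leq \eps_1,\ |x| \geq R \big\} \leq C R^{1 - n/2}.
 \]
\end{enumerate}
\end{proposition}

\begin{proof}
We mostly omit the index $j$; all constants are independent of it. Write $u = u_\Phi$ and $\lambda = \lambda_k (\Phi)$, and let $Y$ be the complexified form domain on $\Phi (\Omega)$.

{\bf Step 1.} We prove an energy estimate. For small complex $\eps$ and $(U, \mu) \in Y \times \C$ define $F (\eps, U, \mu) \in Y' \times \C$ by
\[
 F (\eps, U, \mu) = \bigg( \zeta \mapsto \int_{\Phi (\Omega)} \big( a_\Psi \nabla U \cdot \nabla \zeta - \mu \rho_\Psi U \zeta \big), \ \int_{\Phi (\Omega)} \rho_\Psi U^2 - 1 \bigg).
\]
This map vanishes at $(0, u, \lambda)$, and it is holomorphic and uniformly bounded on a ball of fixed radius around this point. Its derivative in $(U, \mu)$ there is
\[
 (z, \sigma) \mapsto \bigg( \zeta \mapsto \int \big( \nabla z \cdot \nabla \zeta - \lambda z \zeta - \sigma u \zeta \big), \ 2 \int u z \bigg).
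\]
By an expansion into eigenfunctions and the uniform spectral gap, this operator has a uniformly bounded inverse. The contraction argument of the implicit function theorem therefore yields a fixed $\eps_1 > 0$ and a holomorphic family of zeros $(U_\eps, \mu_\eps)$, $|\eps| \leq 2 \eps_1$, whose distance from $(u, \lambda)$ is at most $C \|F (\eps, u, \lambda)\|$. For real $\eps$ we have $U_\eps = u_{\Psi \circ \Phi} \circ \Psi$ by continuity.

The functions $a_\Psi - I$ and $\rho_\Psi - 1$ are $O (|\eps|)$ and supported in $B_{2 \delta} (p)$, where $|u| \leq C$ and $|\nabla u| \leq C \delta$. The H\"older and Sobolev inequalities give $\int_{B_{2 \delta} (p) \cap \Phi (\Omega)} (\delta |\nabla \zeta| + |\zeta|) \leq C \delta^{1 + n/2} \|\zeta\|_{H^1}$. As also $\delta^n \leq \delta^{1 + n/2}$, we obtain
\begin{align}\label{eq:energy}
 \|u - U_\eps\|_{H^1} + |\lambda - \mu_\eps| \leq C |\eps| \delta^{1 + n/2}.
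\end{align}
Thus $w_j = (\eps \delta^2)^{-1} (u - U_\eps) \circ S$ is holomorphic in $\eps$, and $\|\nabla w_j\|_{L^2} + \|w_j\|_{L^{2n/(n-2)}} \leq C$.

{\bf Step 2.} We prove (i). The function $v_j$ solves $\Delta v_j = \lambda u \circ S = \lambda u (p) - \delta^2 \lambda v_j$ with a Neumann condition, so its convergence is smooth by elliptic regularity. Subtracting the equations for $u$ and $U_\eps$ and rescaling, we find for $\zeta \in C_0^\infty (\R^n)$ and large $j$
\begin{align*}
 \int a_\eps \nabla w_j \cdot \nabla \zeta & = - \int \Big( \frac{a_\eps - I}{\eps} \nabla v_j \cdot \nabla \zeta + \frac{\rho_\eps - 1}{\eps} (\Delta v_j) \zeta \Big) \\
 & \quad + \int \rho_\eps \Big( \delta^2 \mu_\eps w_j + \frac{\lambda - \mu_\eps}{\eps} \, u \circ S \Big) \zeta,
\end{align*}
with integrals over the rescaled domain. By Step 1 and local regularity for the conormal problem, $w_j (\eps, \cdot)$ is bounded in each $C^m_{\rm loc}$, uniformly for $|\eps| \leq 2 \eps_1$. The last integral tends to zero by \eqref{eq:energy}. Hence each subsequential limit belongs to $\dot H^1$ and solves \eqref{eq:model}, so it equals $w_\eps$. Vitali's theorem and Cauchy's formula give uniformity in $|\eps| \leq \eps_1$ and convergence of the $\eps$-derivatives.

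{\bf Step 3.} For real $\eps$, $z = u - U_\eps$ solves $- \Delta z = \mu_\eps z + (\lambda - \mu_\eps) u$ outside $B_{2 \delta} (p)$. For $|x| \geq R \geq 4$ we apply \eqref{eq:Moser} with $y = S (x)$ and $s = R \delta/2$. Together with \eqref{eq:energy} this gives $|w_j (\eps, x)| \leq C R^{1 - n/2} + C R^2 \delta^{1 + n/2}$ for large $j$, and (ii) follows.
\end{proof}

By Taylor's formula, the proposition applies in particular to $\Phi_j = \id$, a fixed critical point $p_j = p$ of $u_{\id}|_\Gamma$ and any $\delta_j \to 0$, with $Q = Q (u_{\id}, p)$.

\section{Steering the Hessian and density of counterexamples}\label{sec:main}

In this section we combine many bumps in order to detach the maximum from the boundary. We assume throughout that $\omega$ violates \eqref{eq:Dini}. First we treat a maximum in general position.

\begin{proposition}\label{prop:steer}
Let $\lambda_k > 0$ be simple, with normalized eigenfunction $u = u_{\id}$, and let $\Sigma \subset \Gamma$ be compact. Assume that $u|_\Sigma$ attains its maximum at only one point $p_0$, which lies in the relative interior of $\Sigma$, and that $Q_0 = Q (u, p_0)$ is not scalar and has a positive definite tangential block. Then each neighborhood of the identity in $\cD_\omega$ contains a smooth $\Phi$ such that the maximum of $u_\Phi \circ \Phi$ over $\Sigma$ is attained at a point which is not a local maximum in $\overline \Omega$.
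\end{proposition}

\begin{proof}
{\bf Step 1.} We fix a route for the Hessian. The matrices $\diag (A, b)$ with $A > 0$ and $b < 0$ form a non-empty open subset of the affine space $Q_0 + \cS_0$. This space has dimension at least three and contains exactly one scalar matrix. Choose $Q_*$ in the subset, but not on the line through $Q_0$ and the scalar matrix, and put $P = Q_* - Q_0 \in \cS_0$. There are $\eta, \gamma > 0$ such that all matrices in the closed $\eta$-neighborhood $\cK \subset \cS$ of the segment $[Q_0, Q_*]$ are non-scalar and satisfy $A \geq 4 \gamma I$, and such that $b < 0$ whenever $|Q - Q_*| \leq \eta$. By Lemma \ref{lem:control} (iii) and compactness there is a finite set of profiles such that, for each $Q \in \cK$, one of them satisfies
\begin{align}\label{eq:direction}
 |D^2 h (0) - P| \leq \eta/2.
\end{align}

Choose $r_0 \in (0, 1]$ such that $\partial \Omega \cap B_{2 r_0} (p_0)$ lies in $\Sigma$ and carries a smooth frame $O$, and such that $|D^3 u| \leq 1/r_0$ in $\Omega \cap B_{r_0} (p_0)$. Consider triples $(\Phi, p, r)$, where $\Phi$ is smooth with $\|\Phi - \id\|_{C^1} \leq 2 c_0$, $p \in \Gamma$ and $B_r (p) \subset B_{r_0} (p_0)$. We call such a triple {\em admissible} if
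\begin{enumerate}
 \item[(a)] $\Phi = \id$ on $B_r (p)$;
 \item[(b)] $u_\Phi (p) - u_\Phi (y) \geq \gamma \min \{|y - p|, r\}^2$ for all $y \in \Phi (\Sigma)$;
 \item[(c)] $|D^3 u_\Phi| \leq 1/r$ in $\Omega \cap B_r (p)$.
\end{enumerate}
In this case $p$ is a critical point of $u_\Phi$. After decreasing $\gamma$, the triple $(\id, p_0, r_0)$ is admissible.

{\bf Step 2.} We claim that there is $\kappa \in (0, 1/2)$ with the following property. Let $(\Phi, p, r)$ be admissible with $\|\Phi - \id\|_{C^1} \leq c_0$ and $Q (u_\Phi, p) \in \cK$, and let $0 < \eps \leq \kappa$. Let $\Psi$ be the bump at $p$ with this $\eps$, with $\delta = \kappa r$, and with a profile chosen for $Q (u_\Phi, p)$ according to \eqref{eq:direction}. Then there is $\widetilde p \in \Gamma \cap B_{\delta/2} (p)$ such that $(\Psi \circ \Phi, \widetilde p, \delta/2)$ is admissible and
\begin{align}\label{eq:Euler}
 \big| Q (u_{\Psi \circ \Phi}, \widetilde p) - Q (u_\Phi, p) - \eps P \big| \leq \eta \eps.
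\end{align}

Suppose that this fails for data $(\Phi_j, p_j, r_j)$ and $\eps_j \leq \kappa_j \to 0$. Passing to a subsequence, we may assume that the profile is fixed and that $Q (u_{\Phi_j}, p_j) \to Q \in \cK$; then \eqref{eq:direction} holds for $Q$. The functions $v_j$ in \eqref{eq:vw} satisfy
\[
 v_j (0) = 0, \quad \nabla v_j (0) = 0, \quad D^2 v_j (0) = Q (u_{\Phi_j}, p_j), \quad |D^3 v_j (x)| \leq \kappa_j \ \text{ for}~|x| < 1/\kappa_j.
\]
Hence Proposition \ref{prop:blowup} applies with $R_j = 1/\kappa_j$. It shows that the functions $w_j (\eps_j, \cdot)$ are uniformly bounded on their entire domains and converge smoothly to $h$ on $\overline{B_1^+}$. Moreover, $\widetilde v_j := v_j + \eps_j w_j (\eps_j, \cdot) \to q$ in $C^\infty_{\rm loc}$.

Let $\Sigma_j = S_j^{-1} (\Phi_j (\Sigma))$. On $|x'| \leq 1$ the function $\widetilde v_j (x', \beta_j (x'))$ has Hessian at least $3 \gamma I$ for large $j$, and its gradient at zero is $O (\eps_j)$. Thus it has a unique minimum, corresponding to a point $x_j \in \Sigma_j$ with $|x_j| = O (\eps_j)$, and
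\[
 \widetilde v_j (x) - \widetilde v_j (x_j) \geq \gamma |x - x_j|^2, \quad x \in \Sigma_j \cap B_1.
\]
On $\Sigma_j \setminus B_1$ we have $v_j \geq \gamma$ by (b), and so $\widetilde v_j - \widetilde v_j (x_j) \geq \gamma - O (\eps_j) \geq \gamma/4$. Put $\widetilde p_j = S_j (x_j)$. As the bump is the identity on $B_{\delta_j} (p_j)$, the new triple satisfies (a), and the last two estimates and \eqref{eq:vw} give (b). Property (c) follows from $D^3 \widetilde v_j \to 0$ in $B_1$. Finally, $O (\widetilde p_j) - O (p_j)$ is of order $\delta_j \eps_j$ and $D^2 v_j (x_j) - D^2 v_j (0)$ is of order $\kappa_j \eps_j$. Therefore
\[
 Q (u_{\Psi_j \circ \Phi_j}, \widetilde p_j) = D^2 \widetilde v_j (x_j) + o (\eps_j) = Q (u_{\Phi_j}, p_j) + \eps_j D^2 h (0) + o (\eps_j).
\]
By \eqref{eq:direction}, \eqref{eq:Euler} holds for large $j$. This contradiction proves the claim.

{\bf Step 3.} We iterate the claim. Put $r_m = (\kappa/2)^m r_0$ and $\delta_m = \kappa r_m$. Since \eqref{eq:Dini} fails and $\omega$ is monotone, $\sum_m \omega (\delta_m) = \infty$. Given $\tau \in (0, \kappa]$, we can thus choose $M$ and numbers
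\[
 0 < \eps_m \leq \tau \omega (\delta_m), \quad m = 0, \dots, M - 1, \qquad \text{with} \quad \eps_0 + \dots + \eps_{M - 1} = 1.
\]
Starting from $(\id, p_0, r_0)$, we apply Step 2 with $\eps = \eps_m$ to obtain admissible triples $(\Phi_m, p_m, r_m)$ with $\Phi_{m + 1} = \Psi_m \circ \Phi_m$. Let us check that its two assumptions persist.

The map $\Psi_l - \id$ is supported in $B_{r_l} (p_l) \setminus B_{r_{l + 1}} (p_{l + 1})$, and these balls are nested. Hence the supports are pairwise disjoint and $\Phi_m - \id = \sum_{l < m} (\Psi_l - \id)$. At most two summands contribute at any pair of points, so \eqref{eq:cost} yields
\begin{align}\label{eq:small}
 \|\Phi_m - \id\|_\omega \leq C \tau,
\end{align}
where $C$ depends only on the finite set of profiles. For small $\tau$ this is at most $c_0$. Next, summation of \eqref{eq:Euler} gives
\[
 |Q (u_{\Phi_m}, p_m) - Q_0 - s_m P| \leq \eta s_m, \quad s_m = \eps_0 + \dots + \eps_{m - 1} \leq 1,
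\]
so that $Q (u_{\Phi_m}, p_m) \in \cK$. Thus all $M$ steps can be carried out.

For $\Phi = \Phi_M$ we get $|Q (u_\Phi, p_M) - Q_*| \leq \eta$. Hence $u_\Phi$ has a positive second normal derivative at the critical point $p_M = \Phi (p_M)$, which therefore is not a local maximum. By (b), $p_M$ maximizes $u_\Phi \circ \Phi$ over $\Sigma$. As $\tau$ in \eqref{eq:small} is arbitrarily small, the proof is complete.
\end{proof}

\begin{remark}
For $n = 2$ the space $Q_0 + \cS_0$ is a line, on which the scalar matrix separates $\{A < b\}$ from $\{b < 0 < A\}$. In the disk one has $A < b$, so there is no route as in Step 1. This agrees with the planar theorem of \cite{O26}.
\end{remark}

We now remove the general position assumptions.

\begin{proposition}\label{prop:dense}
Let $\lambda_k > 0$, let $G \subset \R^n$ be open, and let $\Sigma_0 \subset G \cap \Gamma$ be compact and non-empty. Then the set of all $\Phi \in \cD_\omega$ for which $\lambda_k (\Phi)$ is simple and each corresponding eigenfunction $u$ satisfies
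\[
 \max_{\Sigma_0} u \circ \Phi < \sup_{G \cap \Omega} u \circ \Phi
\]
is open and dense.
\end{proposition}

\begin{proof}
Openness follows from \eqref{eq:cont}. Suppose that the set is not dense. By Lemma \ref{lem:simple} there is then a non-empty open set on which $\lambda_k$ is simple and the inequality always fails for $u_\Phi$ or for $- u_\Phi$. Both are relatively closed conditions, so one of them holds on a non-empty open set $\cV \subset \cD_\omega$. After a change of sign,
\[
 \max_{\Sigma_0} u_\Phi \circ \Phi = \sup_{G \cap \Omega} u_\Phi \circ \Phi, \quad \Phi \in \cV.
\]
Let $\Sigma$ be a compact neighborhood of $\Sigma_0$ in $G \cap \Gamma$. Then the following holds.
\begin{itemize}
 \item[$(*)$] For $\Phi \in \cV$, each point at which $u_\Phi \circ \Phi$ attains its maximum over $\Sigma$ is a local maximum in $\overline \Omega$, and at least one such point lies in $\Sigma_0$.
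\end{itemize}
We improve a smooth element of $\cV$ in three steps. Before each step we transport $\Omega$, $\Gamma$, $G$, $\Sigma_0$ and $\Sigma$ by the element found so far, so that $\id \in \cV$, and we write $u = u_{\id}$. In each step $\delta$ is fixed first and the amplitude of the bump is sent to zero afterwards. The deformation then stays in $\cV$ by \eqref{eq:cost}.

{\bf Step 1.} We make the maxima on $\Sigma$ non-degenerate. Let $Z$ be the compact set of maximum points of $u|_\Sigma$. By $(*)$, \eqref{eq:locmax} holds at each $p \in Z$. Assume that the tangential block at $p$ is singular. Lemma \ref{lem:control} (ii) provides $n - 1$ profiles for which the vectors $\nabla' h (0)$ form a basis. By Proposition \ref{prop:blowup} (i) at $\eps = 0$, the same is true of the vectors $\nabla' w (0, 0)$ for a small $\delta$. In view of \eqref{eq:vw}, there are thus fields $\theta_i \in C_0^\infty$ such that, with $\Phi_t = \id + \sum_i t_i \theta_i$, the map
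\[
 (t, y) \mapsto \nabla_\Gamma (u_{\Phi_t} \circ \Phi_t) (y), \quad y \in \Gamma,
\]
written in local coordinates, is a submersion at $(0, p)$. If the tangential block is invertible, this holds for any choice of fields. The property is open in $p$ and survives the addition of further fields. Hence one finite family makes the map transversal to the zero section in a neighborhood of $\{0\} \times Z$. By the parametric form of Sard's theorem there are arbitrarily small $t$ for which all critical points of $u_{\Phi_t} \circ \Phi_t|_\Gamma$ in a fixed neighborhood of $Z$ are non-degenerate. For small $t$ these include all maximum points over $\Sigma$.

{\bf Step 2.} We make the maximum unique. By Step 1 and $(*)$ we may assume that $u|_\Sigma$ has a maximum at some $p \in \Sigma_0$ with $A > 0$. By \eqref{eq:locmax} and Lemma \ref{lem:control} (i) there is a profile with $h (0) = - 3 c < 0$. Choose $R \geq 4$ with $C R^{1 - n/2} < c$ in Proposition \ref{prop:blowup} (ii). Note that $v \geq 0$ on $S^{-1} (\Sigma)$ and $v (0) = 0$. For a small $\delta$ and all small $\eps > 0$ we thus have $v + \eps w < - 2 c \eps$ at the origin, while $v + \eps w \geq - c \eps$ on $S^{-1} (\Sigma) \setminus B_R$. Moreover, the boundary graph over $|x'| \leq R$ lies in $S^{-1} (\Sigma)$, and on it $v + \eps w$ has a positive definite Hessian as a function of $x'$. Hence $u_\Psi \circ \Psi|_\Sigma$ has only one maximum point, and it is non-degenerate. By $(*)$ it lies in $\Sigma_0$.

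{\bf Step 3.} We make the Hessian non-scalar. Let $p \in \Sigma_0$ be the unique, non-degenerate maximum point of $u|_\Sigma$, and assume that $Q = Q (u, p)$ is scalar. Take the profile of Lemma \ref{lem:control} (iv) and a sequence $\delta_j \to 0$. For $\eps$ in a small compact interval $J$ around zero, $q + \eps w_\eps$ is even in $x'$ by uniqueness in \eqref{eq:model}, and its restriction to $\partial \HH$ has a non-degenerate minimum at the origin. By Proposition \ref{prop:blowup} (i) and the implicit function theorem, the restriction of $v_j + \eps w_j (\eps, \cdot)$ to the rescaled boundary has a non-degenerate critical point $x_j (\eps)$, with $x_j (0) = 0$ and $x_j \to 0$ in $C^2 (J)$. Let $\alpha_j (\eps)$ be the value of $\tr Q - n b$ for the deformed eigenfunction at $S_j (x_j (\eps))$; this quantity vanishes for scalar matrices. Again by Proposition \ref{prop:blowup} (i),
\[
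 \alpha_j (\eps) \to (\Delta - n \partial_n^2) V_\eps (0) \quad \text{in}~C^2 (J),
\]
and so $\alpha_j'' (0) \to 2 (\Delta - n \partial_n^2) \widetilde h (0) \neq 0$. Fix $j$ with $\alpha_j'' (0) \neq 0$. Then $\alpha_j (\eps) \neq 0$ for some arbitrarily small $\eps$. For small $\eps$ the point $S_j (x_j (\eps))$ is still the unique, non-degenerate maximum point over $\Sigma$.

After these steps Proposition \ref{prop:steer} applies and yields an element of $\cV$ which violates $(*)$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the countably many balls $G = B_{2 r} (y)$ with rational $r$ and $y$ such that $\overline G \cap \partial \Omega \subset \Gamma$ and $\Sigma_0 = \overline{B_r (y)} \cap \Gamma$ is non-empty. By Baire's theorem, the intersection of the sets of Proposition \ref{prop:dense} over these balls and all $k$ with $\lambda_k > 0$ is a dense $G_\delta$-set. Let $\Phi$ belong to it and let $u$ be a non-constant eigenfunction. If $u \circ \Phi$ had a local maximum at $p \in \Gamma$, we could choose the ball such that $p \in \Sigma_0$ and $u \circ \Phi \leq u (\Phi (p))$ in $G \cap \Omega$, a contradiction. The same applies to $- u$, and (ii) is proven.

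For these $\Phi$ all eigenvalues are simple, and a positive maximum is attained neither on $\Phi (\Gamma)$ nor on $\Phi (\partial \Omega \setminus \Gamma)$, where $u$ vanishes. Hence the set of maps with the property in (i) is dense. It is open by \eqref{eq:cont}, since the eigenfunctions have one sign for $k = 1$ and change sign for $k \geq 2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Apply Theorem \ref{thm:main} (i) with $\Omega = B_1$, $\Gamma = \partial B_1$, $k = 2$ and $\omega \equiv 1$. An open and dense subset of $\cD_\omega$ contains smooth maps $\Phi$ arbitrarily $C^1$-close to the identity. For these, $\xi \mapsto \Phi (\xi)/|\Phi (\xi)|$ is a diffeomorphism of $S^{n-1}$ which is $C^1$-close to the identity. Thus $\Phi (B_1)$ has the stated form with $\|f\|_{C^1}$ small. Both $u$ and $- u$ take positive values, which gives the two inequalities.
\end{proof}

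\section{Stability under the Dini condition}\label{sec:stable}

In this section we prove Theorem \ref{thm:stable}. The following lemma shows that under the Dini condition the Hessian at a boundary extremum can only drift by a small amount.

\begin{lemma}\label{lem:Dini}
Let $Q \in \cS$ be positive definite and $q = \frac{1}{2} x \cdot Q x$. There is $\eta > 0$ with the following property. Let $v \in H^1 (B_1^+) \cap C (\overline{B_1^+})$ satisfy $v (0) = 0$, $v \geq 0$ on $B_1 \cap \partial \HH$, and
\[
 \int_{B_1^+} a \nabla v \cdot \nabla \zeta = - \int_{B_1^+} f \zeta, \quad \zeta \in C_0^\infty (B_1).
\]
Assume that $|a (x) - I| + |f (x) - \tr Q| \leq \sigma (|x|)$ for a positive, non-decreasing function $\sigma$ on $(0, 1]$, and that
\[
 \|v - q\|_\infty + \sigma (1) + \int_0^1 \frac{\sigma (r)}{r} \, \dd r \leq \eta.
\]
Then $v > 0$ in $B_1^+$.
\end{lemma}

\begin{proof}
All polynomials in this proof have degree at most two and are even in $x_n$. There are $\kappa \in (0, 1/2)$ and $c, C > 0$, depending only on $n$, such that the following holds. If $z \in H^1 (B_1^+)$ with $|z| \leq 1$ satisfies $\int a \nabla z \cdot \nabla \zeta = \int (F \cdot \nabla \zeta + g \zeta)$ for all $\zeta \in C_0^\infty (B_1)$, where $|a - I| + |F| + |g| \leq c$, then
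\begin{align}\label{eq:approx}
 |z - H| \leq \kappa^2/2 \quad \text{in}~B_\kappa^+
\end{align}
for a harmonic polynomial $H$ with coefficients bounded by $C$. Indeed, by the Caccioppoli and De Giorgi--Nash estimates, the even extensions of any sequence of such functions with $c \to 0$ have a subsequence converging locally uniformly to a harmonic function bounded by one. The latter differs from its second order Taylor polynomial by at most $C \kappa^3$ in $B_\kappa$, and it suffices to take $C \kappa \leq 1/4$.

Put $r_l = \kappa^l$. Starting from $P_0 = q$ we construct polynomials $P_l$ with $\Delta P_l = \tr Q$, and we write
\[
 e_l = r_l^{-2} \sup_{B_{r_l}^+} |v - P_l|, \qquad E_l = e_l + M \sigma (r_l),
\]
with a large constant $M$. Assume that $e_l \leq 1$ and $|D^2 P_l - Q| \leq 1$. Then $|P_l (0)| \leq e_l r_l^2$, and $P_l \geq - r_l^2$ on $B_{r_l} \cap \partial \HH$ by the sign condition on $v$. As $\nabla P_l (0)$ is tangential, it follows that
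\begin{align}\label{eq:gradP}
 |\nabla P_l| \leq C r_l \quad \text{in}~B_{r_l},
\end{align}
where from now on $C$ may depend on $Q$. Moreover,
\[
 \int a \nabla (v - P_l) \cdot \nabla \zeta = - \int \big( (a - I) \nabla P_l \cdot \nabla \zeta + (f - \tr Q) \zeta \big).
\]
Thus $z (x) = (v - P_l) (r_l x)/(r_l^2 E_l)$ satisfies an equation of the above type with $|F| + |g| \leq C/M$. Fix $M$ with $C/M \leq c/2$ and let $\eta \leq c/2$. With $H$ from \eqref{eq:approx} we set $P_{l + 1} (x) = P_l (x) + E_l r_l^2 H (x/r_l)$ and obtain $e_{l + 1} \leq E_l/2$. As long as the construction runs, we therefore have
\[
 \sum_l E_l \leq 2 e_0 + 2 M \sum_l \sigma (r_l) \leq C \eta \quad \text{and} \quad |D^2 P_l - Q| \leq C \eta.
\]
For small $\eta$ it never stops. By \eqref{eq:gradP}, $\nabla P_l (0) \to 0$, and hence $|\nabla P_l (0)| \leq C \sum_{i \geq l} E_i r_i \leq C \eta r_l$. Altogether $|v - q| \leq C \eta r_l^2$ in $B_{r_l}^+$ for each $l$, that is, $|v - q| \leq C \eta |x|^2$. As $Q$ is positive definite, the assertion follows for small $\eta$.
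\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Suppose that $\Phi_j \to \id$ in $\cD_\omega$ and that $u_j$ are normalized eigenfunctions for $\lambda_k (\Phi_j)$ such that $u_j \circ \Phi_j$ attains a positive maximum at some $y_j \notin \Gamma$; then $y_j \in \Omega$. Along a subsequence, $u_j \circ \Phi_j$ converges uniformly to an eigenfunction $u$ for $\lambda_k$, and $y_j$ converges to a maximum point $p$ of $u$. The function $u$ takes positive values, since it is non-negative for $k = 1$ and changes sign otherwise. By assumption, $p \in \Gamma$ and $Q = Q (u, p) > 0$. Let $p_j$ maximize $u_j \circ \Phi_j$ over a small, fixed, compact neighborhood of $p$ in $\Gamma$. Then $p_j \to p$.

Let $F$ be a smooth local diffeomorphism which maps $\HH$ to $\Omega$ near the origin, with $F (0) = p$ and $D F (0) = O (p)$, and let $z_j = F^{-1} (p_j)$. By the Gram--Schmidt process there are upper triangular matrices $L_j \to I$ such that
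\[
 F_j (x) = \Phi_j \big( F (z_j + L_j x) \big)
\]
has an orthogonal derivative at zero; note that $L_j \HH = \HH$. For small $s > 0$ put
\[
 v_j (x) = \frac{c_j}{s^2} \big( u_j (F_j (0)) - u_j (F_j (s x)) \big), \qquad c_j = \frac{\tr Q}{\lambda_k (\Phi_j) \, u_j (F_j (0))} \to 1.
\]
Then $v_j (0) = 0$ and $v_j \geq 0$ on $B_1 \cap \partial \HH$. The equation in Lemma \ref{lem:Dini} holds with $a (x) = a_{F_j} (s x)$ and $f (x) = c_j \lambda_k (\Phi_j) \rho_{F_j} (s x) u_j (F_j (s x))$. We have $a (0) = I$ and $f (0) = \tr Q$. By the uniform H\"older bound for the eigenfunctions we can take
\[
 \sigma (r) = C (s r)^\alpha + C \|\Phi_j - \id\|_\omega \, \omega (r).
\]
Moreover, $\limsup_j \|v_j - q\|_\infty \leq C s$. Due to \eqref{eq:Dini}, the lemma applies for a small, fixed $s$ and all large $j$. It gives $u_j < u_j (\Phi_j (p_j))$ in $F_j (B_s^+)$. For large $j$ this set contains the maximum point $\Phi_j (y_j)$, a contradiction.

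The statement on the ball follows from this, Theorem \ref{thm:main} (i), and Example \ref{ex:ball} below.
\end{proof}

\begin{example}\label{ex:ball}
Up to positive factors, the second Neumann eigenfunctions of $B_1$ are $u (x) = g (|x|) \, \xi \cdot x/|x|$ with $|\xi| = 1$, where $g$ is strictly increasing on $[0, 1]$ and $g (0) = g' (1) = 0$. The only maximum point is $\xi$, and
\[
 Q (u, \xi) = g (1) \diag \big( I, \lambda_2 - (n - 1) \big).
\]
This matrix is positive definite, because
\[
 \lambda_2 = \frac{\int_0^1 \big( g'^2 + (n - 1) r^{-2} g^2 \big) r^{n - 1} \, \dd r}{\int_0^1 g^2 r^{n - 1} \, \dd r} > n - 1.
\]
Hence the ball satisfies the assumptions of Theorem \ref{thm:stable} with $k = 2$.
\end{example}

\appendix

\section{Generic simplicity of eigenvalues}\label{sec:app}

We prove Lemma \ref{lem:simple} by the classical splitting argument, cf.\ \cite{H05}, moving the Neumann part only.

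\begin{proof}[Proof of Lemma \ref{lem:simple}]
Openness follows from the continuity of the eigenvalues. In a given non-empty open subset of $\cD_\omega$ choose, among the smooth maps, one for which the multiplicity $m$ of $\lambda_k$ is minimal. We may assume that it is the identity. Suppose that $m \geq 2$; then $\lambda = \lambda_k > 0$. Let $u_1, \dots, u_m$ be an orthonormal basis of the eigenspace, and let $\theta \in C_0^\infty (\R^n; \R^n)$ vanish near $\partial \Omega \setminus \Gamma$. By Rellich's theorem \cite[Chapter VII]{Kato} and Hadamard's formula \cite{H05}, the eigenvalues near $\lambda$ for $\id + t \theta$ form $m$ analytic branches, whose derivatives at $t = 0$ are the eigenvalues of the matrix with entries
\[
 \int_\Gamma \big( \nabla u_i \cdot \nabla u_j - \lambda u_i u_j \big) \, \theta \cdot \nu.
\]
By the minimality of $m$ the branches coincide, so this matrix is scalar for each $\theta$. Hence $f = u_1 + i u_2$ satisfies $\nabla f \cdot \nabla f = \lambda f^2$ on $\Gamma$, with the bilinear dot product.

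The function $f$ is continuous and vanishes on $\partial \Omega \setminus \Gamma$. It does not vanish identically on $\Gamma$, by the Neumann condition and unique continuation. Thus $|f|$ attains a positive maximum over $\partial \Omega$ at a point of $\Gamma$. There the tangential part of $\nabla f/f$ is purely imaginary and its normal part is zero. This gives $\lambda \leq 0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR24} N.~Aldeghi and J.~Rohleder, {\it On the first eigenvalue and eigenfunction of the Laplacian with mixed boundary conditions}, arXiv preprint, March 2024.

\bibitem{AB04} R.~Atar and K.~Burdzy, {\it On Neumann eigenfunctions in lip domains}, J. Amer. Math. Soc. 17 (2004), 243--265.

\bibitem{AB26} R.~Atar and K.~Burdzy, {\it A starlike 3-dimensional counterexample to the hot spots conjecture}, arXiv:2610.19908.

\bibitem{B26} R.~Ba\~nuelos, {\it Hot spots on simply connected Lipschitz domains}, arXiv:2611.41035.

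\bibitem{BB99} R.~Ba\~nuelos and K.~Burdzy, {\it On the ``hot spots'' conjecture of J.~Rauch}, J. Funct. Anal. 164 (1999), 1--33.

\bibitem{BPP04} R.~Ba\~nuelos, M.~Pang and M.~Pascu, {\it Brownian motion with killing and reflection and the ``hot-spots'' problem}, Probab. Theory Related Fields 130 (2004), 56--68.

\bibitem{BW99} K.~Burdzy and W.~Werner, {\it A counterexample to the ``hot spots'' conjecture}, Ann. of Math. 149 (1999), 309--317.

\bibitem{C89} L.~A.~Caffarelli, {\it Interior a priori estimates for solutions of fully nonlinear equations}, Ann. of Math. 130 (1989), 189--213.

\bibitem{D24} J.~de Dios Pont, {\it Convex sets can have interior hot spots}, arXiv:2412.06344.

\bibitem{DHT25} J.~de Dios Pont, A.~W.~Hsu and M.~A.~Taylor, {\it Sharp bounds on the failure of the hot spots conjecture}, arXiv:2508.16321.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, Springer, Berlin, 2001.

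\bibitem{H25} L.~Hatcher, {\it A hot spots theorem for the mixed eigenvalue problem with small Dirichlet region}, J. Spectr. Theory 15 (2025), 1367--1382.

\bibitem{H05} D.~Henry, {\it Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations}, London Math. Soc. Lecture Note Ser. 318, Cambridge University Press, 2005.

\bibitem{JN00} D.~Jerison and N.~Nadirashvili, {\it The ``hot spots'' conjecture for domains with two axes of symmetry}, J. Amer. Math. Soc. 13 (2000), 741--772.

\bibitem{JM20} C.~Judge and S.~Mondal, {\it Euclidean triangles have no hot spots}, Ann. of Math. 191 (2020), 167--211; erratum, ibid. 195 (2022).

\bibitem{Kato} T.~Kato, {\it Perturbation Theory for Linear Operators}, Springer, Berlin, 1995.

\bibitem{KR24} J.~B.~Kennedy and J.~Rohleder, {\it On the hot spots conjecture in higher dimensions}, arXiv preprint, 2024.

\bibitem{KM03} V.~Kozlov and V.~Maz'ya, {\it Asymptotic formula for solutions to the Dirichlet problem for elliptic equations with discontinuous coefficients near the boundary}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 2 (2003), 551--600.

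\bibitem{MM16} R.~McOwen and V.~Maz'ya, {\it Differentiability of solutions to the Neumann problem with low-regularity data via dynamical systems}, arXiv:1602.05210.

\bibitem{O26} OpenAI, {\it Strict hot spots and absence of interior critical points on smooth simply connected planar domains}, preprint, 24 September 2026, github.com/openai/math.

\bibitem{U76} K.~Uhlenbeck, {\it Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976), 1059--1078.

\end{thebibliography}

\end{document}
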